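\documentclass{elsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\irm}{{\rm i}}
\newcommand{\esp}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\jet}{\mathcal{J}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\begin{document}

\begin{frontmatter}
\title{On non-uniqueness for weakly hyperbolic equations without lower order terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that uniqueness in the Cauchy problem can fail for the wave equation
$u_{tt}=\dive(a\nabla u)$ with a smooth coefficient $a$ which is positive
except at one point. For coefficients of class $C^\kappa$ in time and Gevrey
of order $s$ in space the same happens for every $s>1+\kappa/2$, and this
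bound is sharp for $\kappa\le2$. The non-uniqueness persists under fully
nonlinear perturbations. As a consequence we obtain a smooth surface,
negatively curved except at one point, which can be bent continuously while
one half of it is held fixed.
\end{abstract}
\end{frontmatter}

\section{Introduction}

This paper is concerned with the uniqueness of solutions to the weakly
hyperbolic Cauchy problem
\beq
\label{CP}
\left\{
\begin{array}{ll}
L_au:=\partial_t^2u-\dive(a(t,x)\nabla u)=0,&\quad (t,x)\in[0,T]\times\Rn,\\
u(0,x)=g_1(x),\quad \partial_tu(0,x)=g_2(x),&
\end{array}
\right.
\eeq
where $a\ge0$ and $\dive$, $\nabla$ act in $x$. The equation is real,
formally self-adjoint, and has no drift or potential. We ask whether a smooth
solution with $g_1=g_2=0$ must vanish, under one of two assumptions:

\medskip
\noindent\boxed{\bf Case 1} the coefficient $a$ is of class $C^\infty$ in $(t,x)$.

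\medskip
\noindent\boxed{\bf Case 2} the coefficient $a$ is of class $C^\kappa$, $\kappa>0$,
with respect to $t$ and of Gevrey class $G^s$ with respect to $x$, where
$s>1+\frac{\kappa}{2}$.

\medskip
In both cases the answer is negative in every dimension, even if $a$ vanishes
at a single point. A non-zero smooth wave can start from that point. Before
giving the precise statements in the next section we review the earlier work.

When $a=a(t)$, Colombini, De Giorgi, Jannelli and Spagnolo \cite{CDS,CJS83}
proved that \eqref{CP} is well-posed in $G^s$ for $s<1+\frac\kappa2$ if
$a\in C^\kappa$, and that this index is optimal. Colombini and Spagnolo
\cite{CS82} showed that a smooth $a(t)\ge0$ need not give well-posedness in
$C^\infty$; see \cite{GG} for a recent account. For equations of order $m$
with time-dependent coefficients, lower order terms of order $l$, and roots of
class $C^\alpha$ which coalesce all together in a uniform way, Garetto and
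Ruzhansky \cite{GR} obtained the range $s<1+\min\{\alpha,\frac{m-l}{l}\}$. For
\eqref{CP} this corresponds to $\kappa=2\alpha$. In all these results the loss
beyond the critical index is only a loss of regularity. The solution is still
unique, and it exists for all analytic data.

For coefficients depending also on $x$, well-posedness in $G^s$ for
$s<1+\frac\kappa2$, $0<\kappa\le2$, is due to Nishitani \cite{Ni}; see also
\cite{DA}, and \cite{B,OT} for equations of higher order. These theorems give
uniqueness only when the coefficients are sufficiently Gevrey regular in $x$.
Our Theorem \ref{THM:case2} shows that this restriction is necessary, with
the same index.

The closest earlier result is the example of Colombini, Jannelli and Spagnolo
\cite{CJS87}. They found smooth functions $a(t)\ge0$ and $V(t,x)$ such that
\[
\partial_t^2u-a(t)\partial_x^2u+V(t,x)u=0
\]
has a non-zero smooth solution vanishing for $t\le0$. The potential is
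essential there, since uniqueness holds for $V=0$, and the equation
degenerates on the whole initial line. Lower order terms are also responsible
for the non-uniqueness in \cite{DG,Ho,Na}. Examples without local solvability
were given in \cite{CS89,E} and, for Monge--Amp\`ere equations, in \cite{Kh}.
We know of no earlier example of non-uniqueness for \eqref{CP} with a smooth
coefficient. Theorem \ref{THM:case1} removes the potential and reduces the
degenerate set to a point, which is the least possible.

We use two classical ideas: amplification by a coefficient periodic in time,
as in \cite{CDS,CS82}, and a cascade of frequencies tending to infinity as
$t\to0$, as in \cite{DG,P,CJS87}. In the classical constructions one writes
down the solution and then defines a coefficient by dividing by it. We proceed
differently. We solve the equation forward in time, and at each stage we choose
a small perturbation of $a$, depending on the solution found so far, which
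passes some energy to a lower frequency. This frequency is then amplified
until it dominates. Nothing has to be cancelled exactly, and the example is
obtained by compactness.

The method is stable enough for nonlinear problems. The amplification can be
made almost as fast as the energy inequality allows, so quadratic errors are
negligible, much as in proofs of nonlinear instability \cite{Gr}. This gives
a continuum of solutions with the same Cauchy data for nonlinear perturbations
of \eqref{CP}. It applies in particular to the hyperbolic Monge--Amp\`ere
equation and to isometric embeddings of surfaces, for which we refer to
\cite{HH}.

In the sequel functions are real-valued unless stated otherwise, and
$\widehat f(\xi)=\int\esp^{-\irm x\cdot\xi}f(x)\,dx$.

\numberwithin{equation}{section}

\section{Main results}

We write
\[
\Sigma=[-T,T]\times\Rn,\qquad \cone=\{(t,x):|x|\le t\}.
\]
A smooth function supported in $\cone$ has zero Cauchy data at $t=0$. We begin
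with Case 1.

\begin{thm}\label{THM:case1}
Let $n\ge1$. There exist $T>0$ and $a,u\in C^\infty(\Sigma)$ such that
\begin{itemize}
\item[(i)] $a(0,0)=0$, and $a>0$ at every other point of $\Sigma$;
\item[(ii)] $L_au=0$ in $\Sigma$;
\item[(iii)] $(0,0)\in\supp u\subset\cone$.
\end{itemize}
\end{thm}

\begin{rem}\label{REM:nondiv}
If $n=1$ then $U(t,x)=\int_{-\infty}^xu(t,x')\,dx'$ solves
$U_{tt}=aU_{xx}$. It also satisfies (iii), because $\int u\,dx$ is affine in
$t$ and vanishes for $t\le0$. So the non-divergence form behaves in the same
way, here and in Theorem \ref{THM:case2}.
\end{rem}

For Case 2 we use Gevrey classes with constants uniform in $x$.

\begin{defn}
Let $s>1$ and $\kappa>0$. We say that $f\in C^\kappa([-T,T];G^s)$ if there is
$C>0$ such that
\[
\|\partial_x^\beta f(\cdot,x)\|_{C^\kappa([-T,T])}\le C^{|\beta|+1}(\beta!)^s
\]
for all $x\in\Rn$ and all multi-indices $\beta$.
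\end{defn}

\begin{thm}\label{THM:case2}
Let $n\ge1$, $\kappa>0$ and
\[
s>1+\frac{\kappa}{2}.
\]
There exist $T>0$, $a\in C^\kappa([-T,T];G^s)$ and
$u\in C^\infty(\Sigma)\cap C^2([-T,T];G^s)$ satisfying (i)--(iii) of Theorem
\ref{THM:case1}.
\end{thm}

\begin{rem}
For $\kappa\le2$ and $s<1+\frac\kappa2$, uniqueness in this class holds by
\cite{Ni}. Hence the index $1+\alpha$ of \cite{GR}, with $\alpha=\kappa/2$, is
the threshold for uniqueness itself once the coefficient may depend on $x$. We
do not decide the case $s=1+\frac\kappa2$, and we do not prove a matching
uniqueness theorem for $\kappa>2$.
\end{rem}

The coefficient in Theorem \ref{THM:case1} will vanish to infinite order at
the origin. Two consequences follow at once.

\begin{cor}
Let $a$ be the coefficient of Theorem \ref{THM:case1}.
\begin{itemize}
\item[(i)] Every smooth $\tilde a\ge0$ vanishing to infinite order at the origin
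is a limit in $C^\infty$ of non-negative coefficients for which local
uniqueness in \eqref{CP} fails at the origin.
\item[(ii)] Let $\check a(t,x)=a(-t,x)$ and $t_0\in[-T,0)$. For an open dense set
of Cauchy data in $C^\infty(\Rn)^2$ at time $t_0$, which contains some
polynomials, the equation $L_{\check a}v=0$ has no solution
$v\in C^2([t_0,0];\mathcal D'(\Rn))$.
\end{itemize}
\end{cor}
\begin{pf}
For (i) take $\tilde a+\chi_\delta(a-\tilde a)$, where $0\le\chi_\delta\le1$ is a
cut-off at scale $\delta\to0$. For (ii) let $\check u(t,x)=u(-t,x)$. The quantity
$\langle v_t,\check u\rangle-\langle v,\check u_t\rangle$ is constant and vanishes at $t=0$.
The Cauchy data of $u$ at $-t_0$ are not zero, since the equation is strictly
hyperbolic for $t>0$ and $(0,0)\in\supp u$. So the data of $v$ lie in a
closed hyperplane.
\end{pf}

We now turn to nonlinear equations. Let
$\jet v=(v,\nabla v,v_t,\nabla v_t,\nabla^2v)$. We call $F(t,x,Y)$ a
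\emph{superlinear perturbation} if it is smooth near $\Sigma\times\{Y=0\}$, and
$F$ and $\partial_YF$ vanish at $Y=0$. No sign or structure condition is
imposed, although $F$ may contain second derivatives.

\begin{thm}\label{THM:nonlinear}
The functions $a,u$ in Theorem \ref{THM:case1} can be chosen so that the
following holds for every superlinear perturbation $F$. There are $\eps_0>0$
and a continuous map $[-\eps_0,\eps_0]\ni\eps\mapsto u_\eps\in C^\infty(\Sigma)$
such that
\beq
\label{NL}
L_au_\eps=F(t,x,\jet u_\eps),\qquad \supp u_\eps\subset\cone,\qquad
u_\eps=\eps u+O(\eps^2).
\eeq
The germs of the functions $u_\eps$ at the origin are pairwise distinct.
\end{thm}

Our last result is geometric. Here $(t,y)$ are coordinates in the plane and
$\cone=\{|y|\le t\}$.

\begin{thm}\label{THM:surfaces}
There are a closed disc $D\subset\R^2$ centred at the origin and
$w\in C^\infty(D)$, with $w_{yy}>0$ in $D$ and $\det D^2w<0$ in
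$D\setminus\{0\}$, such that the following hold for small $|\eps|$.
\begin{itemize}
\item[(i)] There is a continuous family of pairwise distinct functions
$w_\eps\in C^\infty(D)$ with $w_0=w$ and
\[
\det D^2w_\eps=\det D^2w\ \text{ in }D,\qquad w_\eps=w\ \text{ in }D\setminus\cone.
\]
\item[(ii)] There is a continuous family of pairwise non-congruent embeddings
$X_\eps\in C^\infty(D;\R^3)$, all inducing the same metric, such that
$X_0(t,y)=(t,y,w(t,y))$ and $X_\eps=X_0$ in $D\setminus\cone$.
\end{itemize}
\end{thm}

\begin{rem}
Since $w_{yy}>0$, the line $t=0$ is non-characteristic in (i) and is not an
asymptotic curve in (ii), and the surface has no planar point. If the
curvature were negative at the origin too, both problems would be strictly
hyperbolic and the half $t\le0$ would determine the solution near the origin.
\end{rem}

\section{Reduction to a sequence of stages and preliminary analysis}

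We treat the two cases together. Let
\[
N_j=j^q,\qquad \nu_j=j^{q+2},\qquad c_j=\nu_j/k_j,
\]
where $q$, the frequencies $k_j$ and a weight $\omega$ are chosen as follows.
In Case 1,
\[
q=3,\qquad k_j=\esp^j,\qquad \omega(r)=\log^2(\esp+r)-1 .
\]
In Case 2 we fix $\sigma$ with $\frac1s<\sigma<\frac{2}{2+\kappa}$ and an integer
$q\ge1$ with $q+2<\sigma sq$, and put
\[
k_j=\nu_j^{1/\sigma},\qquad \omega(r)=r^{1/s}.
\]
In both cases $\omega$ is increasing and concave on $[0,\infty)$ with
$\omega(0)=0$, hence subadditive. Moreover $c_j\to0$, and
\beq
\label{scales}
\log r=o(\omega(r))\ \text{ as }r\to\infty,\qquad \omega(k_j)=o(N_j)\ \text{ as }j\to\infty.
\eeq
We always take $j\ge j_0$, where $j_0$ is large and will be increased finitely
many times. In particular we may assume that
\[
1\le\nu_j\le k_j,\qquad c_j\le\tfrac1{12},\qquad 1\le k_{j+1}/k_j\le3,\qquad 1\le c_j/c_{j+1}\le3.
\]
Constants denoted by $C$ never depend on $j$. Until the end of Subsection
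\ref{SS:ampl} they do not depend on $j_0$ or on the solution either.

We first construct the periodic coefficient. Let $\ell=3\pi/4$. Given
$A(t)>0$ and $r>0$, let $M(r)$ be the matrix which maps $(ry(0),y'(0))$ to
$(ry(\ell),y'(\ell))$ for the solutions of $y''+r^2A(t)y=0$.

\begin{prop}\label{prop_A}
There are a smooth $\ell$-periodic function $A$, with $1\le A\le4$ and $A=1$ near
$0$, and constants $\gamma>\frac9{10}\log2$ and $R>1$, such that
\begin{itemize}
\item[(i)] $\frac12\int_0^\ell(A')_+A^{-1}\,dt=\log2$;
\item[(ii)] $M(1)$ has a real eigenvalue of modulus $\esp^{-\gamma}$;
\item[(iii)] $\|M(r)\|\le\esp^{\gamma/2}$ for $r\notin[R^{-1},R]$.
\end{itemize}
\end{prop}
\begin{pf}
Consider first the step function equal to $4$ on $(\pi/4,\pi/2)$ and to $1$ on
the rest of $[0,\ell]$. For $r=1$, a time $\pi/2$ with $A=1$ maps $(y,y')$ to
$(y',-y)$, and a time $\pi/4$ with $A=4$ maps $(y,y')$ to $(y'/2,-2y)$. So $M(1)$
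has the eigenvalues $-1/2$ and $-2$. Let $A$ be a mollification of this step
function, increasing once and decreasing once in each period. Then (i) holds.
Since $M(1)$ depends continuously on $A\in L^1(0,\ell)$, (ii) holds if the
mollification is fine enough.

It remains to see that $\|M(r)\|\to1$ as $r\to0$ and as $r\to\infty$. For small $r$
this follows from $|(r^2y^2+y'^2)'|\le3r(r^2y^2+y'^2)$. For large $r$ we put
$h=\frac12A'A^{-3/2}$ and use the identity
\[
\big(r^2A^{1/2}y^2+A^{-1/2}y'^2+hyy'\big)'=h'yy'.
\]
The right-hand side is $O(1/r)$ times the expression in brackets, and that
expression equals $r^2y^2+y'^2$ at $t=0$ and $t=\ell$.
\end{pf}

Let $t_j=\sum_{i\ge j}\ell(N_i+2)/\nu_i$, so that $t_j\sim\ell/j$, and let
$T=t_{j_0}\le1$. The $j$-th stage is the interval $I_j=[t_{j+1},t_j]$. We divide it,
from left to right, into intervals $I_j'$, $I_j''$, $I_j'''$ of lengths
$\ell/\nu_j$, $\ell/\nu_j$, $\ell N_j/\nu_j$, and write $I_j''=[t_j',t_j'']$. Fix a smooth
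non-decreasing function $\psi_0$ equal to $0$ near $0$ and to $1$ near $\ell$, and set
\[
a_0(t)=
\begin{cases}
c_{j+1}^2+(c_j^2-c_{j+1}^2)\,\psi_0(\nu_j(t-t_{j+1})),&t\in I_j',\\
c_j^2,&t\in I_j'',\\
c_j^2A(\nu_j(t-t_j'')),&t\in I_j'''.
\end{cases}
\]

Next we perturb $a_0$ on the intervals $I_j''$. Fix $\chi\in C_0^\infty(0,\ell)$ with
$\chi\ge0$ and $\int\chi=1$, and put
\[
\omega_j=\omega(Rk_{j+1}),\qquad \delta_j=\esp^{-4\omega_j}.
\]
By \eqref{scales} and subadditivity, $\log k_j=o(\omega_j)$ and $\omega_j=o(N_j)$. Let
\beq
\label{def_Z}
Z_j(t,x)=\delta_j\,\chi(\nu_j(t-t_j'))\cos\big(\zeta_j\cdot x+\tau_j(t-t_j')+\vartheta_j\big),
\eeq
where the parameters
\beq
\label{param}
|\zeta_j|\le Rk_{j+1},\qquad|\tau_j|\le4R\nu_j,\qquad\vartheta_j\in[0,2\pi]
\eeq
will be chosen later. With $Z=\sum_jZ_j$ we define, for $0<t\le T$,
\beq
\label{def_a1}
a_1=\frac{a_0+\partial_t^2Z}{1+\Delta Z},\qquad b=a_1-a_0 .
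\eeq
Thus $b=0$ outside the intervals $I_j''$, and on $I_j''$
\beq
\label{def_b}
b=\frac{\Box Z_j}{1+\Delta Z_j},\qquad\Box=\partial_t^2-c_j^2\Delta.
\eeq
This particular form of $b$ will be used in Section \ref{SEC:surfaces}.

For a function $f=\sum_{\eta\in\mathbb Z\zeta_j}f_\eta\esp^{\irm\eta\cdot x}$ we put
$\|f\|_*=\sum|f_\eta|\esp^{3\omega(|\eta|)}$. This norm is submultiplicative. We have
$\|\partial_t^i\partial_x^\beta Z_j\|_*\le C_{i,\beta}k_j^{i+|\beta|}\esp^{-\omega_j}$, so a geometric
series gives
\beq
\label{est_b}
\|\partial_t^ib\|_*\le C_{i,p}\,k_j^{-p}\quad\text{on }I_j,\qquad\text{for all }i,p.
\eeq
In particular $c_j^2/9\le a_1\le4c_j^2$ on $I_j$. So $L_{a_1}$ is strictly hyperbolic
with smooth coefficients for $t>0$, and its speed of propagation is at most
$1/4$.

\begin{prop}\label{prop_reg}
For any choice of the parameters \eqref{param}, the function $a_1$, extended by
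zero to $t\le0$, belongs to $C^\infty(\Sigma)$ in Case 1 and to
$C^\kappa([-T,T];G^s)$ in Case 2.
\end{prop}
\begin{pf}
By \eqref{est_b} we have $\|\partial_t^ia_1\|_*\le C_ic_j^2\nu_j^i$ on $I_j$. Hence
\[
|\partial_t^i\partial_x^\beta a_1|\le C_im_\beta\,c_j^2\nu_j^i,\qquad
m_\beta=\sup_{r\ge0}r^{|\beta|}\esp^{-3\omega(r)}<\infty .
\]
In Case 1 the right-hand side tends to $0$ as $j\to\infty$, for all $i$ and $\beta$.

In Case 2 we have $m_\beta\le C^{|\beta|+1}(\beta!)^s$ and $c_j^2\nu_j^\kappa\to0$, since
$2/\sigma-2>\kappa$. Write $\kappa=i+\theta$ with $i$ an integer and $0\le\theta<1$. The time
derivatives of order at most $i$ tend to $0$ as $t\to0$. If $t\in I_j$ and $t'<t$,
then the increment of $\partial_t^i\partial_x^\beta a_1$ between $t'$ and $t$ is at most
\[
Cm_\beta\,\nu_j^{-\theta}\min\{1,\nu_j(t-t')\}\le Cm_\beta(t-t')^\theta .
\]
Here we used that $t'\in I_j\cup I_{j+1}$ when $t-t'\le1/\nu_j$.
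\end{pf}

We measure a smooth function $u$, compactly supported in $x$, by
\begin{gather*}
E_u(t,\xi)=\big(a_0(t)|\xi|^2|\widehat u(t,\xi)|^2+|\partial_t\widehat u(t,\xi)|^2\big)^{1/2},\\
\|u\|_t=\big\|\esp^{(2-t)\omega(|\xi|)}E_u(t,\xi)\big\|_{L^2_\xi}.
\end{gather*}
Suppose that $L_{a_1}u=0$. On $I_j'$ and $I_j'''$ we have
$\partial_tE_u^2=a_0'|\xi|^2|\widehat u|^2$. Therefore
\beq
\label{est_ramp}
E_u(t_{j+1},\xi)\le E_u(t_j',\xi),\qquad \|u\|_t\le3\|u\|_{t_{j+1}}\quad\text{for }t\in I_j',
\eeq
and, by Proposition \ref{prop_A}(i),
\beq
\label{est_crude}
\|u\|_t\le2^{N_j}\|u\|_{t_j''}\quad\text{for }t\in I_j'''.
\eeq
On the middle interval we need a commutator estimate.

\begin{prop}\label{prop_weight}
If $L_{a_1}u=0$, then $\|u\|_t\le C\|u\|_{t_j'}$ for $t\in I_j''$.
\end{prop}
\begin{pf}
Let $\Omega(\xi)=1+\min\{\omega(|\xi|),\lambda\}$, where $\lambda>0$ is a truncation
parameter. Put $\Lambda=\esp^{(2-t)\Omega(D)}$, $P=\Lambda\nabla u$, $Q=\Lambda u_t$ and
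$B=\Lambda b\Lambda^{-1}-b$. With inner products in $L^2(\Rn)$,
\begin{multline}
\label{energy}
\tfrac12\tfrac{d}{dt}\big\{(a_1P,P)+(Q,Q)\big\}\\
=\tfrac12(b_tP,P)-(a_1P,\Omega P)-(Q,\Omega Q)+(\dive BP,Q).
\end{multline}
For all $\xi,\eta$ we have
\begin{gather*}
|\Omega(\xi)-\Omega(\xi-\eta)|\le\omega(|\eta|),\qquad
\Omega(\xi)\le(1+\omega(|\eta|))\,\Omega(\xi-\eta),\\
|\xi|\,|\Omega(\xi)-\Omega(\xi-\eta)|\le2|\eta|\,(1+\omega(|\eta|))\,\Omega(\xi).
\end{gather*}
The first line follows from subadditivity and gives the second one for
$|\xi|\le2|\eta|$. For $|\xi|>2|\eta|$ we use that, by concavity, the slope of
$\min\{\omega,\lambda\}$ on $[|\xi|/2,\infty)$ is at most $2\Omega(\xi)/|\xi|$. Consequently
\[
|\xi|\,\big|\esp^{(2-t)(\Omega(\xi)-\Omega(\xi-\eta))}-1\big|
\le C\esp^{3\omega(|\eta|)}\,\Omega(\xi)^{1/2}\,\Omega(\xi-\eta)^{1/2}.
\]
Summing over the Fourier coefficients of $b$ we obtain, uniformly in $\lambda$,
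\begin{gather*}
|(\dive BP,Q)|\le C\|b\|_*\|\Omega^{1/2}P\|\,\|\Omega^{1/2}Q\|,\\
|(bP,\Omega P)|\le C\|b\|_*\|\Omega^{1/2}P\|^2 .
\end{gather*}
By \eqref{est_b} and $c_j\ge1/k_j$, both terms are absorbed by
$-c_j^2\|\Omega^{1/2}P\|^2-\|\Omega^{1/2}Q\|^2$. Also $|b_t|\le2a_1$. So the right-hand side
of \eqref{energy} is at most $(a_1P,P)$. We apply Gronwall's lemma and let
$\lambda\to\infty$.
\end{pf}

\section{Proof in Cases 1 and 2: Theorem \ref{THM:case1} and Theorem \ref{THM:case2}}

We say that $u$ is \emph{concentrated at $t_j$} if $0<\|u\|_{t_j}<\infty$ and there is
$\xi_0$ such that
\beq
\label{conc}
R^{-1}k_j\le|\xi_0|\le Rk_j,\qquad E_u(t_j,\xi_0)\ge\esp^{-3\omega(Rk_j)}\|u\|_{t_j}.
\eeq
The main step is to carry this property through one stage.

\begin{prop}\label{prop_stage}
Let smooth Cauchy data at $t_{j+1}$ be supported in $|x|\le1/2$ and concentrated
at $t_{j+1}$. Then the parameters of $Z_j$ can be chosen so that the solution of
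$L_{a_1}u=0$ on $I_j$ is concentrated at $t_j$, and
\beq
\label{est_stage}
\|u\|_{t_j}\ge\esp^{\gamma N_j-8\omega_j}\|u\|_{t_{j+1}},\qquad
\|u\|_t\le C2^{N_j}\|u\|_{t_{j+1}}\quad\text{for }t\in I_j.
\eeq
\end{prop}

The second inequality holds for any choice of the parameters, by
\eqref{est_ramp}, \eqref{est_crude} and Proposition \ref{prop_weight}. The rest is
proved in the next two subsections. We write $c,k,\nu,\delta,N$ for
$c_j,k_j,\nu_j,\delta_j,N_j$, so that $\nu=ck$, and we normalise $\|u\|_{t_{j+1}}=1$. All
the solutions below are supported in $|x|\le1$.

\subsection{Transfer to the frequency $k_j$}

Let $\xi_0$ be given by \eqref{conc} at $t_{j+1}$, and put
\[
\xi_1=k\,\xi_0/|\xi_0|,\qquad \zeta=\xi_1-\xi_0,\qquad \mu=c|\xi_0| .
\]
Then $|\zeta|\le Rk_{j+1}$, $\mu\le3R\nu$ and $c^2|\zeta|^2=(\mu-\nu)^2$. By Proposition
\ref{prop_A}(ii), the equation $y''+a_0(t)k^2y=0$ has a real solution on
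$I_j''\cup I_j'''$ with
\beq
\label{def_y}
\nu^2y^2+y'^2=1\ \text{ on }I_j'',\qquad \nu^2y^2+y'^2=\esp^{-2\gamma N}\ \text{ at }t=t_j.
\eeq
We consider the Wronskian
\[
W(t)=y(t)\,\partial_t\widehat u(t,\xi_1)-y'(t)\,\widehat u(t,\xi_1).
\]
It satisfies
\beq
\label{W_prime}
W'(t)=\irm\,y(t)\,\xi_1\cdot\widehat{b\nabla u}(t,\xi_1).
\eeq
Our aim is to choose $Z_j$ so that
\beq
\label{W_lower}
|W(t_j'')|\ge\tfrac14\esp^{-7\omega_j}.
\eeq

Let $u^0$ be the solution of $\Box u^0=0$ on $I_j''$ with the same Cauchy data as $u$ at
$t_j'$. These data do not depend on $Z_j$. With $\theta=t-t_j'$ we can write, on $I_j''$,
\[
\widehat{u^0}(t,\xi_0)=f_+\esp^{\irm\mu\theta}+f_-\esp^{-\irm\mu\theta},\qquad
y=y_+\esp^{\irm\nu\theta}+y_-\esp^{-\irm\nu\theta}.
\]
Here $|y_\pm|=1/(2\nu)$. By \eqref{conc} and \eqref{est_ramp},
\beq
\label{f_lower}
2\mu^2(|f_+|^2+|f_-|^2)=E_u(t_j',\xi_0)^2\ge\esp^{-6\omega_j}.
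\eeq
In view of \eqref{def_b} and \eqref{W_prime}, the first variation of $W(t_j'')$ with
respect to $Z_j$ is the linear functional
\[
\Phi(Y)=\irm\int_{I_j''}y(t)\,\xi_1\cdot\big[(\Box Y)\nabla u^0\big]^{\wedge}(t,\xi_1)\,dt .
\]
Take $Y=z(t)\esp^{\irm\zeta\cdot x}$ with $z$ complex-valued and compactly supported in the
interior of $I_j''$. Integrating by parts we find
\begin{align*}
\Phi(Y)&=-k|\xi_0|\int z\,\big(\partial_t^2+(\mu-\nu)^2\big)\big(y\,\widehat{u^0}(t,\xi_0)\big)\,dt\\
&=4\mu\nu k|\xi_0|\int z\,\big(y_+f_+\esp^{\irm(\mu+\nu)\theta}+y_-f_-\esp^{-\irm(\mu+\nu)\theta}\big)\,dt,
\end{align*}
because the terms with frequencies $\pm(\mu-\nu)$ are annihilated. Suppose that
$|f_+|\ge|f_-|$, the other case being symmetric, and choose
$z=\chi(\nu\theta)\esp^{-\irm(\mu+\nu)\theta}$. Since $\chi\ge0$ and $\int\chi=1$, we have
$\varkappa:=\sup_{|r|\ge2}|\widehat\chi(r)|<1$. Using \eqref{f_lower} and $k\ge\nu$ we get
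\[
|\Phi(Y)|\ge4\mu\nu k|\xi_0|\,\frac{(1-\varkappa)|f_+|}{2\nu^2}
\ge(1-\varkappa)|\xi_0|\,\esp^{-3\omega_j}\ge\esp^{-3\omega_j}.
\]
Hence one of the functions ${\rm Re}\,Y$, ${\rm Im}\,Y$, which we call $Y_0$, satisfies
\beq
\label{Phi_lower}
|\Phi(Y_0)|\ge\tfrac12\esp^{-3\omega_j}.
\eeq
Both $Z_j=\delta Y_0$ and $Z_j=-\delta Y_0$ have the form \eqref{def_Z}--\eqref{param}. We
denote the corresponding quantities by $b^\pm$, $u^\pm$, $W^\pm$.

We now estimate the error. By \eqref{def_b},
\[
\|b^\pm\|_{W^{1,\infty}}\le k^C\delta,\qquad\|b^\pm\mp\delta\,\Box Y_0\|_{L^\infty}\le k^C\delta^2.
\]
Proposition \ref{prop_weight} gives $\|\nabla u^\pm\|_{H^1}\le k^C$ on $I_j''$. The difference
$u^\pm-u^0$ has zero data at $t_j'$ and solves $\Box(u^\pm-u^0)=\dive(b^\pm\nabla u^\pm)$. So
$\|\nabla(u^\pm-u^0)\|_{L^2}\le k^C\delta$. As the supports lie in the unit ball, it follows that
\[
\|b^\pm\nabla u^\pm\mp\delta(\Box Y_0)\nabla u^0\|_{L^1(\Rn)}\le k^C\delta^2 .
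\]
We integrate \eqref{W_prime} over $I_j''$ and subtract. Since $W^+(t_j')=W^-(t_j')$, we
obtain from \eqref{Phi_lower}
\[
|W^+(t_j'')-W^-(t_j'')|\ge2\delta|\Phi(Y_0)|-k^C\delta^2
\ge\esp^{-7\omega_j}-k^C\esp^{-8\omega_j}\ge\tfrac12\esp^{-7\omega_j}.
\]
So \eqref{W_lower} holds for one of the two signs, and we fix that sign.

\subsection{Amplification}\label{SS:ampl}

On $I_j'''$ we have $b=0$, so $W$ is constant. By \eqref{def_y} and the
Cauchy--Schwarz inequality,
$|W(t_j)|\le\nu^{-1}\esp^{-\gamma N}E_u(t_j,\xi_1)$. Since $u$ is supported in the unit ball,
we also have $E_u(t_j,\xi_1)\le C\|u\|_{t_j}$. Thus \eqref{W_lower} yields
\beq
\label{norm_lower}
\|u\|_{t_j}\ge\esp^{\gamma N-8\omega_j},
\eeq
which is the first inequality in \eqref{est_stage}.

Across $I_j'''$ the vector $(c|\xi|\widehat u,\partial_t\widehat u)$ is multiplied by
$M(|\xi|/k)^N$. By Proposition \ref{prop_A}(iii), the frequencies outside the annulus
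$R^{-1}k\le|\xi|\le Rk$ contribute to $\|u\|_{t_j}$ at most
$\esp^{\gamma N/2}\|u\|_{t_j''}\le C\esp^{\gamma N/2}$. By \eqref{norm_lower} and $\omega_j=o(N)$,
this is less than $\frac12\|u\|_{t_j}$. Therefore
\[
\tfrac12\|u\|_{t_j}\le Ck^{n/2}\esp^{2\omega(Rk)}\max_{R^{-1}k\le|\xi|\le Rk}E_u(t_j,\xi).
\]
This implies \eqref{conc} and proves Proposition \ref{prop_stage}.

\subsection{Conclusion of the proof}

From now on $j_0$ is fixed. Let $0<\varrho\le1/4$, and let $\varphi\ge0$ be a non-zero smooth
function supported in $|x|\le\varrho$ with $\esp^{2\omega(|\xi|)}\widehat\varphi\in L^2$. Any such
bump function of Gevrey order less than $s$ will do in Case 2, and of any Gevrey
order in Case 1. Consider the data
\[
u(t_J,x)=0,\qquad u_t(t_J,x)=\varphi(x)\cos(k_Jx_1).
\]
Then $\|u\|_{t_J}\le C_\varphi\esp^{2\omega(k_J)}$, while $E_u(t_J,(k_J,0,\dots,0))$ tends to
$\frac12\int\varphi>0$ as $J\to\infty$. So these data are concentrated at $t_J$ for some
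$J=J(\varrho)\ge j_0+1/\varrho$.

We apply Proposition \ref{prop_stage} for $j=J-1,\dots,j_0$ in turn. This is possible
because the support stays in $|x|\le\varrho+t/4\le1/2$. We obtain parameters
\eqref{param} and a solution $u^\varrho$ on $[t_J,T]$, which is concentrated at $T$. We
normalise it by $\|u^\varrho\|_T=1$. Put $S_j=N_{j_0}+\dots+N_j$. For $t\in I_j$, $j<J$,
the inequalities \eqref{est_stage} give
\[
\|u^\varrho\|_t\le C2^{N_j}\exp\Big(-\sum_{i=j_0}^j(\gamma N_i-8\omega_i)\Big).
\]
Now $N_j=o(S_j)$, $\omega_i=o(N_i)$ and $\gamma>\frac9{10}\log2$. Hence
\beq
\label{decay}
\|u^\varrho\|_t\le C\,2^{-\frac9{10}S_j}\qquad\text{for }t\in I_j,
\eeq
with $C$ independent of $\varrho$ and $j$.

Let $\varrho\to0$. For each $j$ the parameters \eqref{param} lie in a compact set, so
along a diagonal sequence they converge for all $j$. The limit defines $a_1$. By
\eqref{decay}, Poincar\'e's inequality and the equation, all derivatives of
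$u^\varrho$ are bounded on $[t',T]\times\Rn$ for each $t'>0$. So a subsequence converges, with
all derivatives, to a solution $u$ of $L_{a_1}u=0$ in $(0,T]\times\Rn$. It is supported
in $|x|\le t/4$, and it satisfies \eqref{decay} by Fatou's lemma. The lower bound
$\max_{|\xi|\le Rk_{j_0}}E_{u^\varrho}(T,\xi)\ge\esp^{-3\omega(Rk_{j_0})}$ passes to the limit, so
$u\ne0$.

The right-hand side of \eqref{decay} is $O(k_j^{-p})$ for every $p$. On $I_j$ each
derivative of $a_1$, as well as $1/c_j$, is bounded by a constant times a power of
$k_j$. Using the equation for the time derivatives, we see that every derivative of
$u$ tends to $0$ uniformly as $t\to0$. So $u$, extended by zero, is a smooth solution
in $\Sigma$. In Case 2 the weight in $\|u\|_t$ is at least $\exp|\xi|^{1/s}$, and the
same argument gives $u\in C^2([-T,T];G^s)$. If $u$ vanished near the origin, it
would vanish for small $t>0$, and then everywhere by strict hyperbolicity. So
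$(0,0)\in\supp u$.

Finally, let $\psi$ be a function on $\R$ which vanishes on $(-\infty,0]$, is positive on
$(0,\infty)$ and is constant on $[1,\infty)$. We take it smooth in Case 1 and of class
$G^s$ in Case 2. Put
\[
a=a_1+\psi(|x|^2-t^2)+\psi(-t).
\]
The added terms vanish exactly on $\cone$. Hence $L_au=0$, and $a$ vanishes only at the
origin. Together with Proposition \ref{prop_reg}, this proves Theorems
\ref{THM:case1} and \ref{THM:case2}.

\section{Proof in the nonlinear case: Theorem \ref{THM:nonlinear}}

Let $a_1$ and $u$ be the functions constructed above in Case 1. We will find
solutions supported in $|x|\le t/4$. We may therefore replace $a$ by $a_1$, assume
that $F=0$ for $|x|\ge2$, and work in $0<t\le T$. We write $L=L_{a_1}$ and
\[
[f]_m=\|f(t)\|_{H^{m+1}}+\|f_t(t)\|_{H^m},\qquad
\Gamma(t)=\frac12\int_t^T\sup_x\frac{(\partial_ta_1)_+}{a_1}\,dt' .
\]
The function $\Gamma$ is non-increasing. By Proposition \ref{prop_A}(i) the interval
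$I_j'''$ contributes $N_j\log2$ to it, while $I_j'\cup I_j''$ contributes $O(1)$. So
$\Gamma(t)=(\log2+o(1))S_j$ for $t\in I_j$. Together with \eqref{decay} this gives, on $I_j$,
\beq
\label{Gamma}
[u]_m\le C_m\esp^{-\frac45\Gamma},\qquad k_j^p\le C_p\esp^{\frac1{10}\Gamma},\qquad|\Gamma'|\le Ck_j
\eeq
for all $m$ and $p$. The point is that the energy inequality loses the factor
$\esp^\Gamma$, whereas the square of $u$ is $O(\esp^{-\frac85\Gamma})$.

\subsection{Estimate for the linearised equation}

\begin{prop}\label{prop_lin}
There is $\eta>0$ with the following property. Let $H(t,x)$ be a smooth vector
function with
\beq
\label{hyp_H}
|H|+|\nabla_{t,x}H|\le\eta\,\esp^{-\frac45\Gamma}.
\eeq
Then the equation $Lf=H\cdot\jet f+\phi$ is strictly hyperbolic with speed at most
$1/4$. There is an energy $\En(f)$, depending on $H$, such that on $I_j$ its smooth
solutions with compact support in $x$ satisfy
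\beq
\label{est_lin}
C^{-1}c_j[f]_0\le\En\le C[f]_0,\qquad
\tfrac12(\En^2)'\le(C-\Gamma')\En^2+\|\phi\|_{L^2}\En .
\eeq
\end{prop}
\begin{pf}
Write the second order part of $H\cdot\jet f$ as
$\sum g_{ik}\partial_i\partial_kf+\sum h_i\partial_if_t$, with $g$ symmetric. By \eqref{Gamma} we have
$|g|+|h|\le c_j^2/100$ if $\eta$ is small. So the characteristic speeds are real,
distinct and at most $3c_j\le1/4$. Put
\[
\En^2=\int\Big(f^2+f_t^2+a_1|\nabla f|^2+\sum g_{ik}\partial_if\,\partial_kf\Big)dx .
\]
We multiply the equation by $f_t$ and integrate by parts. In $\frac12(\En^2)'$, the terms
containing $H$ or its first derivatives are at most
$C\esp^{-\frac45\Gamma}c_j^{-2}\En^2\le C\En^2$. Apart from $\int(f+\phi)f_t\,dx$, the only other term is
\[
\tfrac12\int\partial_ta_1|\nabla f|^2dx\le-\Gamma'\int a_1|\nabla f|^2dx
\le\big(-\Gamma'+C|\Gamma'|\esp^{-\frac45\Gamma}c_j^{-2}\big)\En^2 .
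\]
The last product is bounded, again by \eqref{Gamma}.
\end{pf}

In particular, when $\phi=0$ the function $\esp^{\Gamma-Ct}\En$ is non-increasing. Hence
\beq
\label{unique}
Lf=H\cdot\jet f,\quad[f]_0=o(\esp^{-\Gamma})\ \text{ as }t\to0\qquad\Longrightarrow\qquad f=0 .
\eeq

\subsection{Estimate of the remainder}

Let $v$ solve $Lv=F(t,x,\jet v)$ with the same Cauchy data as $\eps u$ at time $t_J$. A
smooth solution exists locally in time by the standard theory of fully nonlinear
strictly hyperbolic equations \cite[Chapter 16]{T}. It can be continued as long as
its Sobolev norms stay bounded and the equation stays uniformly strictly
hyperbolic. Put $r=v-\eps u$ and $m_0=n+4$, and consider an interval $[t_J,t^*)$ on which
\beq
\label{boot}
[r]_{m_0}\le|\eps|\,\esp^{-\frac45\Gamma}.
\eeq
Below, no constant depends on $J$ or $\eps$.

By \eqref{Gamma}, \eqref{boot}, Sobolev embedding and the equation, $\jet v$ and its first
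derivatives in $(t,x)$ are $O(|\eps|\esp^{-\frac45\Gamma})$. So for small $\eps$ the functions
\[
H=\partial_YF(t,x,\jet v),\qquad H_0=\int_0^1\partial_YF(t,x,\theta\jet v)\,d\theta
\]
satisfy \eqref{hyp_H}. Since $Lv=H_0\cdot\jet v$, the support of $v$ stays in $|x|\le t/4$.

Let $m\ge m_0$ and $|\beta|\le m$. Differentiating $Lr=F(t,x,\jet v)$ in $x$ we obtain
\[
L\partial^\beta r=H\cdot\jet\partial^\beta r+\phi_\beta,\qquad
\phi_\beta=[L,\partial^\beta]r+\eps H\cdot\jet\partial^\beta u+R_\beta,
\]
where $R_\beta=\partial^\beta\big(F(t,x,\jet v)\big)-H\cdot\jet\partial^\beta v$. We estimate the three terms
in $L^2$. By \eqref{est_b} the commutator is at most $C_mc_j^2[r]_m$. By \eqref{Gamma} the
second term is at most $C_m\eps^2\esp^{-\frac85\Gamma}$. Each term of $R_\beta$ is at least quadratic
in $\jet v$ and contains at most $m-1$ derivatives of it. So the Gagliardo--Nirenberg
inequalities give
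\[
\|R_\beta\|_{L^2}\le C_m\|\jet v\|_{W^{1,\infty}}\|\jet v\|_{H^{m-1}}
\le C_m\esp^{-\frac45\Gamma}[r]_m+C_m\eps^2\esp^{-\frac85\Gamma}.
\]
Put $\En_m^2=\sum_{|\beta|\le m}\En(\partial^\beta r)^2$. Since $[r]_m\le C_mc_j^{-1}\En_m$, the estimate
\eqref{est_lin} yields
\[
\tfrac12(\En_m^2)'\le(C_m-\Gamma')\En_m^2+C_m\eps^2\esp^{-\frac85\Gamma}\En_m,\qquad\En_m(t_J)=0 .
\]
As $\Gamma$ is non-increasing, Gronwall's lemma gives
\[
\En_m(t)\le C_m\eps^2\esp^{-\Gamma(t)}\int_{t_J}^t\esp^{-\frac35\Gamma}dt'\le C_m\eps^2\esp^{-\frac85\Gamma(t)}.
\]
Using \eqref{Gamma} once more we arrive at
\beq
\label{est_r}
[v-\eps u]_m\le C_m\eps^2\esp^{-\frac32\Gamma}\qquad\text{for all }m.
\eeq
For $|\eps|\le\eps_0$, with $\eps_0$ independent of $J$, this improves \eqref{boot}. So $v$ exists
and satisfies \eqref{est_r} on the whole of $[t_J,T]$.

\subsection{Conclusion of the proof}

As $J\to\infty$, a subsequence converges to a solution $u_\eps$ on $(0,T]\times\Rn$ which is
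supported in $|x|\le t/4$ and satisfies \eqref{est_r}. By \eqref{est_r}, \eqref{Gamma} and
the equation, all its derivatives tend to $0$ as $t\to0$, uniformly in $\eps$. Extending
it by zero we obtain \eqref{NL}.

There is only one solution with this support satisfying \eqref{est_r}, because
\eqref{unique} applies to the difference of two of them. The family $u_\eps$ is
relatively compact in $C^\infty(\Sigma)$, so this uniqueness implies continuity in $\eps$.

Finally, suppose that $u_\eps=u_{\eps'}$ near the origin, with $\eps\ne\eps'$. Then the two
functions agree for all small $t$, and \eqref{est_r} gives $[u]_0=O(\esp^{-\frac32\Gamma})$. By
\eqref{unique} with $H=0$ we get $u=0$, a contradiction. Theorem \ref{THM:nonlinear} is
proved.

\section{Proof for surfaces: Theorem \ref{THM:surfaces}}\label{SEC:surfaces}

We take $n=1$ and the functions of Case 1, with $a_0$ and $Z$ extended by zero to $t\le0$.
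We may assume that $j_0$ was chosen so large that $|Z_{xx}|\le1/2$, and
$|Z_x|\le t/2$ for $t\ge0$. Let $\psi_1$ be a smooth function which vanishes on $(-\infty,0]$ and
has $\psi_1''>0$ on $(0,\infty)$. Put
\[
z(t,x)=\frac{x^2}{2}+\int_0^t(t-t')a_0(t')\,dt'+Z(t,x)+\psi_1(x-t)+\psi_1(-x-t).
\]
Then $z_{xx}\ge1/2$ in $\Sigma$, and $z_{tt}>0$ except at the origin. By \eqref{def_a1}, the
function $\tilde a=z_{tt}/z_{xx}$ coincides with $a_1$ on $\cone$. So Theorem
\ref{THM:nonlinear} holds for $L_{\tilde a}$, with solutions supported in $|x|\le t/4$.

\subsection{Reduction to the wave equation}

We use the partial Legendre transform
\[
y=z_x(t,x),\qquad w(t,y)=xy-z(t,x).
\]
The map $(t,x)\mapsto(t,y)$ is a diffeomorphism of $\Sigma$ which fixes the origin and
sends $\{|x|\le t/4\}$ into $\{|y|\le t\}$. We have
\[
w_{yy}=\frac1{z_{xx}},\qquad w_{ty}=-\frac{z_{tx}}{z_{xx}},\qquad
w_{tt}=-z_{tt}+\frac{z_{tx}^2}{z_{xx}} .
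\]
Hence $w_{yy}>0$, and $\det D^2w=-\tilde a$ is negative except at the origin. For a function
$v(t,y)$ we have
\begin{gather*}
\det D^2(w+v)-\det D^2w=\mathcal Bv+\det D^2v,\\
\mathcal Bv=w_{yy}v_{tt}-2w_{ty}v_{ty}+w_{tt}v_{yy}.
\end{gather*}
Let $f(t,x)=v(t,z_x(t,x))$. The chain rule gives
\begin{gather*}
f_{tt}=v_{tt}+2z_{tx}v_{ty}+z_{tx}^2v_{yy}+z_{ttx}v_y,\\
(\tilde af_x)_x=(z_{tt}v_y)_x=z_{ttx}v_y+z_{tt}z_{xx}v_{yy},
\end{gather*}
and therefore
\[
L_{\tilde a}f=z_{xx}\,\mathcal Bv .
\]
Consider now an equation
\beq
\label{eq_v}
\mathcal Bv=\mathcal N(t,y,Dv,D^2v),
\eeq
where $\mathcal N$ is smooth and vanishes to second order at $(Dv,D^2v)=0$. We rewrite it
in terms of $f$ and solve for $f_{tt}$ by the implicit function theorem. For small $f$ it
becomes $L_{\tilde a}f=F(t,x,\jet f)$ with a superlinear perturbation $F$. By Theorem
\ref{THM:nonlinear}, equation \eqref{eq_v} has a continuous family of smooth solutions
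$v_\eps$ supported in $\cone$, with $v_0=0$ and with pairwise distinct germs at the origin.

\subsection{Conclusion of the proof}

Let $D$ be the closed disc of radius $T/2$ centred at the origin. Assertion (i) follows
by taking $\mathcal N=-\det D^2v$ and $w_\eps=w+v_\eps$.

For (ii) we use Darboux's reduction. Let $g=dt^2+dy^2+dw^2$ be the metric induced by
$X_0$. We look for a height function $h=w+v$ such that the metric
\[
g-dh^2=dt^2+dy^2+e,\qquad e=dw^2-dh^2=-2\,dw\,dv-dv^2,
\]
is flat. By Brioschi's formula, its Gauss curvature multiplied by its determinant equals
\[
-\tfrac12\big(\partial_y^2e_{11}-2\partial_t\partial_ye_{12}+\partial_t^2e_{22}\big)+\mathcal Q(e,De),
\]
where $\mathcal Q$ is a quadratic form in $De$ with coefficients smooth in $e$. When $e$ is
replaced by $d\phi^2$, for a function $\phi$, the first term equals $\det D^2\phi$. So flatness
means that
\[
\mathcal Bv=-\det D^2v+\mathcal Q(e,De).
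\]
Since $e$ and $De$ are smooth functions of $(t,y,Dv,D^2v)$ vanishing at $(Dv,D^2v)=0$,
this equation has the form \eqref{eq_v}. Let $v_\eps$ be its solutions and
$h_\eps=w+v_\eps$.

The metric $g-dh_\eps^2$ is flat in $D$ and equals $dt^2+dy^2$ in the connected set
$D\setminus\cone$. As $D$ is simply connected, there is a unique local isometry
$\Psi_\eps:(D,g-dh_\eps^2)\to\R^2$ which is the identity in $D\setminus\cone$. It is obtained by
parallel transport and integration along segments, so it depends continuously on $\eps$
in $C^\infty(D)$. Also $\Psi_0$ is the identity. For small $\eps$ the map
\[
X_\eps=(\Psi_\eps,h_\eps)
\]
is therefore an embedding. It induces the metric $g$ and equals $X_0$ in $D\setminus\cone$.

Suppose that an isometry of $\R^3$ takes $X_\eps$ to $X_{\eps'}$. It fixes pointwise the
negatively curved surface $X_0(D\setminus\cone)$, which lies in no plane, so it is the
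identity. Hence $v_\eps=v_{\eps'}$ in $D$, and $\eps=\eps'$. This completes the proof of
Theorem \ref{THM:surfaces}.

\begin{thebibliography}{99}

\bibitem{B} M. D. Bronshtein, The Cauchy problem for hyperbolic operators with
characteristics of variable multiplicity, Trudy Moskov. Mat. Obshch. 41 (1980) 83--99.

\bibitem{CDS} F. Colombini, E. De Giorgi, S. Spagnolo, Sur les \'equations hyperboliques
avec des coefficients qui ne d\'ependent que du temps, Ann. Scuola Norm. Sup. Pisa
Cl. Sci. (4) 6 (1979) 511--559.

\bibitem{CJS83} F. Colombini, E. Jannelli, S. Spagnolo, Well-posedness in the Gevrey
classes of the Cauchy problem for a non-strictly hyperbolic equation with coefficients
depending on time, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 10 (1983) 291--312.

\bibitem{CJS87} F. Colombini, E. Jannelli, S. Spagnolo, Nonuniqueness in hyperbolic
Cauchy problems, Ann. of Math. (2) 126 (1987) 495--524.

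\bibitem{CS82} F. Colombini, S. Spagnolo, An example of a weakly hyperbolic Cauchy
problem not well posed in $C^\infty$, Acta Math. 148 (1982) 243--253.

\bibitem{CS89} F. Colombini, S. Spagnolo, Some examples of hyperbolic equations without
local solvability, Ann. Sci. \'Ecole Norm. Sup. (4) 22 (1989) 109--125.

\bibitem{DA} P. D'Ancona, Gevrey well-posedness of an abstract Cauchy problem of weakly
hyperbolic type, Publ. RIMS Kyoto Univ. 24 (1988) 433--449.

\bibitem{DG} E. De Giorgi, Un esempio di non unicit\`a della soluzione del problema di
Cauchy, relativo ad una equazione differenziale lineare a derivate parziali di tipo
parabolico, Rend. Mat. e Appl. (5) 14 (1955) 382--387.

\bibitem{E} Yu. Egorov, On a linear hyperbolic equation with smooth coefficients without
solutions, Banach Center Publ. 33 (1996) 61--66.

\bibitem{GR} C. Garetto, M. Ruzhansky, On the well-posedness of weakly hyperbolic
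equations with time-dependent coefficients, J. Differential Equations 253 (2012)
1317--1340; arXiv:1107.2565.

\bibitem{GG} M. Ghisi, M. Gobbino, Fifty years of wave equations with time-dependent
propagation speeds: a variational perspective and new frontiers, arXiv:2608.24286.

\bibitem{Gr} E. Grenier, On the nonlinear instability of Euler and Prandtl equations,
Comm. Pure Appl. Math. 53 (2000) 1067--1091.

\bibitem{HH} Q. Han, J.-X. Hong, Isometric Embedding of Riemannian Manifolds in
Euclidean Spaces, Amer. Math. Soc., Providence, 2006.

\bibitem{Ho} L. H\"ormander, Non-uniqueness for the Cauchy problem, in: Lecture Notes in
Math. 459, Springer, 1975, pp. 36--72.

\bibitem{Kh} M. A. Khuri, Counterexamples to the local solvability of Monge--Amp\`ere
equations in the plane, Comm. Partial Differential Equations 32 (2007) 665--674.

\bibitem{Na} S. Nakane, Non-uniqueness in the Cauchy problem for partial differential
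operators with multiple characteristics I, Comm. Partial Differential Equations 9 (1984)
63--106.

\bibitem{Ni} T. Nishitani, Sur les \'equations hyperboliques \`a coefficients h\"old\'eriens
en $t$ et de classe de Gevrey en $x$, Bull. Sci. Math. (2) 107 (1983) 113--138.

\bibitem{OT} Y. Ohya, S. Tarama, Le probl\`eme de Cauchy \`a caract\'eristiques multiples
dans la classe de Gevrey (coefficients h\"old\'eriens en $t$), in: Hyperbolic Equations and
Related Topics (Katata/Kyoto, 1984), Academic Press, 1986, pp. 273--306.

\bibitem{P} A. Pli\'s, On non-uniqueness in Cauchy problem for an elliptic second order
differential equation, Bull. Acad. Polon. Sci. 11 (1963) 95--100.

\bibitem{T} M. E. Taylor, Partial Differential Equations III: Nonlinear Equations,
Springer, New York, 1996.

\end{thebibliography}

\end{document}
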